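# Non-Gibbs stationary measures for homogeneous Glauber dynamics via Fisher information inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Holley–Stroock theorem states that, in dimensions one and two, every stationary measure of a finite range Glauber dynamics is a Gibbs measure. We show that this fails in high dimension, even for a translation invariant potential. The example is the heat-bath dynamics of a continuous finite range potential with a compact spin space. The proof exhibits an almost conserved quantity and bounds the associated Fisher information from below.

## 1. Introduction

Let $S$ be a compact metric space with a probability measure $ds$ of full support, and let $\Phi$ be a continuous finite range potential on $S^{\mathbb Z^d}$. Write $\omega^{z,s}$ for the configuration $\omega$ with its spin at $z$ replaced by $s$, and let $\gamma_z(ds|\omega)$ be the probability measure proportional to $\exp(-\sum_{A\ni z}\Phi_A(\omega^{z,s}))\,ds$. The *heat-bath Glauber dynamics* has generator
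$$L=\sum_z L_z,\qquad L_z\psi(\omega)=\int\big(\psi(\omega^{z,s})-\psi(\omega)\big)\,\gamma_z(ds|\omega)$$
(see [15, Chapter I]). A probability measure $\nu$ is *Gibbs* for $\Phi$ if and only if
$$\nu(L_z\psi)=0\quad\text{for all $z$ and all local continuous }\psi. \tag{1.1}$$
It is *stationary* as soon as the sum of these identities over $z$ holds.

The two notions often agree. For stochastic Ising models, Holley [8] proved this when both $\Phi$ and $\nu$ are translation invariant; see also Künsch [13]. Holley and Stroock [9] removed both assumptions for $d\le2$, and Fritz [4] obtained analogues for gradient diffusions.

For $d\ge3$ the question has remained open. The expectation that detailed balance forces all stationary measures to be Gibbs is recorded in [3], and the Ising case is Problem IV.7.1 of Liggett [15]. The closest negative result known to us concerns deterministic gradient equations with spatially varying coefficients [6]. We prove that the expectation is false, even for homogeneous systems.

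**Theorem 1.1.** *For every sufficiently large $d$ there are a compact metric spin space $(S,ds)$ and a continuous, finite range, translation invariant potential $\Phi$ on $S^{\mathbb Z^d}$ whose heat-bath dynamics has a stationary measure that is not Gibbs for $\Phi$.*

Our spin space is uncountable and our dimension is very large. The theorem does not decide the case of finite spin spaces, in particular the nearest-neighbour Ising model. Continuous spins are used only to obtain Proposition 2.1.

### 1.1. Sketch of the approach

Let $\mu$ be Gibbs, let $\nu=g^2\mu$, and put
$$D_z(g)=\iint\big(g(\omega^{z,s})-g(\omega)\big)^2\,ds\,d\mu .$$
This is a Fisher information of $\nu$ relative to $\mu$ at the site $z$. By reversibility,
$$\nu(L_zu)=-\tfrac12\iint\big(g^2(\omega^{z,s})-g^2(\omega)\big)\big(u(\omega^{z,s})-u(\omega)\big)\,\gamma_z(ds|\omega)\,d\mu .$$
Apply Cauchy–Schwarz to this Stein identity, as in the local Pinsker inequalities of [14]. With $\operatorname{osc}_zu$ the oscillation of $u$ in the spin at $z$, we get
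$$|\nu(L_zu)|\le O(1)\sqrt{D_z(g)\;\nu\big((\operatorname{osc}_zu)^2\big)} . \tag{1.2}$$

Suppose that an extensive quantity $u$ were conserved by all updates except those near the origin. Imposing a chemical potential for $u$ far away could then drive a current through the origin, in violation of (1.1). Exact conservation is impossible, since all updates have positive rate. By (1.2), however, it is enough that violations be rare.

We obtain such a $u$ by storing the design of a large noisy circuit in the phases of infinitely many layers. The inhomogeneity then belongs to the Gibbs measure $\mu$ and not to the potential. The circuit acts back on the layers, so we must show that the current cannot destroy the design. A Poincaré inequality does this.

### 1.2. Outline of the paper

Section 2 defines the potential. Section 3 constructs $u$ and proves the local inequalities. Section 4 proves Theorem 1.1. The Appendices contain the proofs deferred from Section 2.

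The parameters are fixed in the order $K,\varepsilon,q,m,\varepsilon',n_0$, with $\varepsilon,\varepsilon'$ small and the others large. The letters $c,C$ denote absolute constants. Constants in $O(\cdot)$ and $\operatorname{poly}(\cdot)$ may depend on the parameters, but not on $n_0$ until the net of Section 4.1 has been fixed. Lattice distances use the supremum norm.

## 2. A homogeneous potential that runs circuits

### 2.1. Two phases with a Poincaré inequality

Let $k=1000$. For closed $\omega\subset\mathbb R^k$ put $\hat\omega=\omega+[-2,2]^k$. The one-colour Widom–Rowlinson model is the Poisson process of intensity $\lambda$ weighted by $e^{-\lambda|\hat\omega|}$.

We regard it as a system on $\mathbb Z^k$ whose spin at $y$ is the part of $\omega$ in the *cell* $y+[0,1]^k$. The spin space is the compact space $\mathcal K$ of closed subsets of $[0,1]^k$, with the Hausdorff topology and the Poisson a priori measure. The empty set is an isolated point of $\mathcal K$. The potential is continuous and translation invariant, and cells at distance at least 5 do not interact. Let $\Pi_i$, $1\le i\le5^k$, be the conditional expectation given the cells outside the $i$-th residue class modulo 5.

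**Proposition 2.1.** *For every $\varepsilon'>0$ there are $\lambda$ and Gibbs measures $\pi^0,\pi^1$ with the following properties. A given cell is occupied with $\pi^0$-probability at most $\varepsilon'$, and empty with $\pi^1$-probability at most $\varepsilon'$. Under either measure,*
$$\operatorname{Var}f\le O(1)\sum_i\|f-\Pi_if\|_2^2\qquad(f\in L^2). \tag{2.1}$$

Such a gap in a pure phase agrees with the predictions of [10]. The proof is in Appendix A.

### 2.2. The potential

Write sites as $(b,t,p,y)\in\mathbb Z^m\times\mathbb Z\times\mathbb Z^{123}\times\mathbb Z^k$. We call $b$ the *slice* and $t$ the *time*; the latter is a lattice coordinate. Each slice has a *lower* and an *upper sheet*. A *location* $x$ consists of a sheet and a pair $(t,p)$. Each pair $(x,y)$ carries a bit $\eta_{x,y}$ and $J$ elements of $\mathcal K$, so that $S=(\{0,1\}\times\mathcal K^J)^2$. Bits have the uniform a priori measure.

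The *potential parents* of $x$ are the locations of its sheet at time $t-1$ with $|p'-p|\le C$. If $x$ is in an upper sheet, we add the corresponding locations in the lower sheets of the slices $b'$ with $|b'-b|\le1$.

An *instruction* is a list of at most $C$ potential parents, called the *parents*, together with a Boolean function of their bits at the same $y$. The instruction *off* has no parents and value 0. We take $J$ so large that the pattern of empty and nonempty sets at $(x,y)$ can encode any instruction.

The potential $\Phi$ has two kinds of terms.

* For each $x$, each of the $J$ *layers* indexed by $y$ has the Widom–Rowlinson energy.
* Each $(x,y)$ has energy $-\log(1-\varepsilon)$ if its bit obeys its instruction, and $-\log\varepsilon$ otherwise.

This potential is continuous, of finite range and translation invariant.

A *design* assigns an instruction to every location, all but finitely many in each sheet being off. Sample the layers independently from $\pi^0$ or $\pi^1$ so as to spell out the design. Let the $\xi_{x,y}$ be independent and equal to $*,0,1$ with probabilities $1-2\varepsilon,\varepsilon,\varepsilon$. The layers and the $\xi$'s form the *noise*. Let $\eta_{x,y}$ follow its instruction if $\xi_{x,y}=*$, and equal $\xi_{x,y}$ otherwise.

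An *error* is an instruction that differs from the design. A *fault* is an error or a value $\xi\neq*$. For fixed $y$, these occur independently at different locations, with probabilities at most $J\varepsilon'$ and $3\varepsilon$ respectively. Errors do not percolate, so each bit has finitely many ancestors and $\eta$ is well defined.

Let $\mu$ be the law of the resulting configuration. Conditioning successively in $t$ shows that its single-site conditional laws are the $\gamma_z$. Hence **$\mu$ is Gibbs for $\Phi$**. We also write $\mu$ for the law of the noise, and extend $\nu=g^2\mu$ accordingly.

### 2.3. Circuits and programs

Consider a layered Boolean circuit with degrees at most $C$, with $\operatorname{poly}(n)$ levels, and with at most $CKn$ gates per level.

**Lemma 2.2.** *For large $n$ the circuit is realized by a design in one sheet. Levels are $H$ time units apart, with $H$ of order $n^{2/15}$. A gate is one location. An edge is a* wire *of at most $n^{1/2}$ locations, at most $C$ of which read its source. Wires and gates are disjoint and are called* pieces.

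*(a) Each wire delivers the bit of its source, outside an event of probability at most $\varepsilon^{1/13}$ determined by the set of faults in the wire.*

*(b) For $s\ge1$, a piece has at most $Cs^{12}$ locations within distance $s$ of other pieces.*

*(c) Pieces not incident with a common gate are at distance at least $n^{1/40}$.*

*A circuit in an upper sheet may start at time $0$ by reading the outputs of up to three circuits that end at time $0$ in neighbouring lower sheets, with values of $n$ within a factor $2$ of its own. Then (b) holds for its union with any one of these, and (c) holds after its first level.*

A *program* acts on at most $12K$ one-bit registers by a sequence of *operations*. An operation overwrites a register with a function of at most three registers. We represent a register, at each level of a circuit, by a *bundle* of $n$ gates.

A gate *fails* if it is a fault, or if the event in (a) occurs for one of its incoming wires. A bundle is *bad* if more than $n/100$ of its gates fail, and *perfect* if at most $n/K$ fail. It is *clean* if all but at most $n/20$ of its bits agree. Failures are independent. Hence, for small $\varepsilon$, a bundle is bad with probability at most $\varepsilon^{cn}$ and imperfect with probability at most $e^{-2n}$.

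**Lemma 2.3.** *Every fixed program has a circuit as above, each level of which consists of one bundle per register and at most $n$ auxiliary gates, with the following properties.*

*(a) Outside an event of probability at most $\varepsilon^{Kn}$ the following holds. Let $f$ be the number of bad bundles and unclean initial bundles. The majority values of the final bundles result from a run of the program with at most $2f$ arbitrary changes of a register, and at most $2f$ final bundles are unclean.*

*(b) Suppose that the initial bundles have at most $2n/K$ wrong bits each and that all later bundles are perfect. Then every bundle has at most $2n/K$ wrong bits.*

Both lemmas are proved in Appendix B.

## 3. Local inequalities

### 3.1. An almost conserved quantity

A *net* is a directed bipartite graph of degree at most 3, whose vertices are *places* $v$ and *transitions* $e$. Put $c_{ve}=1$ if $v$ is a target of $e$, $c_{ve}=-1$ if it is the source of $e$, and $c_{ve}=0$ otherwise. Places have weights $w_v\in(0,1]$ such that
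$$\sum_vc_{ve}w_v=0 \tag{3.1}$$
for all but finitely many transitions, called *roots*.

Each vertex has a bundle size $n\ge n_0$, and sizes at graph distance at most 10 are within a factor 2. Vertices are identified with slices in such a way that
$$\min\{\operatorname{dist}(b,b'),5\}\le|b-b'|\le\operatorname{dist}(b,b'), \tag{3.2}$$
where $\operatorname{dist}$ is the graph distance. The design puts a *rotor* in the lower sheet of each transition and a *counter* in the upper sheet of each place.

These are programs made of *assignments*. An assignment sets one data register to an arbitrary function of the data registers. It evaluates a disjunctive normal form in two scratch registers and copies the result. Thus one arbitrary change of a register causes at most two wrong changes of data bits. Registers start at 0 unless they are copied from another sheet.

**Rotors.** Let $X(0),\dots,X(2K-1)$ be the cyclic sequence of words
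$$0^K,\ 10^{K-1},\ \dots,\ 1^K,\ 01^{K-1},\ \dots,\ 0^{K-1}1 .$$
For $x\in\{0,1\}^K$ put $\zeta(x)=\sum_{r=0}^{K-1}(1-2x_r)e^{i\pi r/K}$, and define the *angle*
$$\varphi(x)=\frac K\pi\arg\frac{\zeta(x)}{\zeta(0^K)}\in\mathbb R/2K\mathbb Z ,$$
with $\arg0=0$. Then $\varphi(X(i))=i$. Within Hamming distance $K/20$ of the code $\{X(i)\}$ we have $|\zeta|\ge K/2$, so changing one bit changes $\varphi$ by at most 2.

A rotor has inputs numbered $1,\dots,2K-1$ and $K$ output bits. It writes $X(i)$ if input $i$ alone is on, and $X(0)$ otherwise. It then makes $2K$ passes over the output, flipping a bit whenever this lowers the distance to the code.

**Counters.** A counter has inputs numbered $1,\dots,2K$, copies of the outputs of the adjacent rotors, and an output $x\in\{0,1\}^{6K}$ of Hamming weight $|x|$. It writes $1^{2K+i}0^{4K-i}$ if input $i$ alone is on, and takes $i=0$ otherwise. It then makes $2K$ passes over $x$. It flips a bit whenever this lowers by 1 the *residual*
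$$\operatorname{dist}\Big(|x|-\sum_ec_{ve}\varphi_e,\;2K\mathbb Z\Big),$$
where the angles $\varphi_e$ are computed from the copies.

From now on, outputs, angles and residuals refer to the majority values of the actual final bundles at $y=0$. Let $2Ku_v$ be the real number nearest to $|x|$ that is congruent to $\sum_ec_{ve}\varphi_e$ modulo $2K$, with ties broken by a fixed rule. Then $|u_v|\le4$. Define the formal sum
$$u=\sum_vw_vu_v .$$

Call $v$ *safe* if its residual is at most $K/2$ and the adjacent rotors are within $K/40$ of the code. At a safe place, changing one output bit of the counter leaves $u_v$ unchanged. Changing one output bit of rotor $e$ changes $u_v$ by $c_{ve}/2K$ times the small increment of $\varphi_e$. By (3.1), **an update outside the root slices conserves $u$ if the places it affects are safe**.

**Lemma 3.1.** *There is an absolute constant $c_1\in(0,1]$ such that $\mu(v\text{ is unsafe})\le\varepsilon^{c_1Kn}$.*

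*Proof.* The probability that the counter and its rotors contain $cK$ bad bundles is at most $(\operatorname{poly}(n)\varepsilon^{cn})^{cK}$. By Lemma 2.3(a), we may therefore assume that there are $F\le K/100$ wrong changes of data bits, including wrong copies.

In a rotor, the distance to the code starts at most $K$. It increases only at wrong changes, by 1 each time. While positive, it decreases in every pass free of wrong changes. So it reaches 0 and ends at most $F$.

In the counter, the residual computed from the copies starts at most $K$, and a wrong change alters it by at most 2. There are thus at most $K+2F$ correct flips, and $0<|x|<6K$ throughout. Hence a flip is available whenever the residual is at least 1. As before, the residual falls below 1 and ends at most $1+2F$. The true residual is at most $1+4F\le K/2$. ∎

### 3.2. A Poincaré inequality

Let $b$ be a slice within distance 2 of the net, and let $n$ be the size of a nearest vertex. Let $U=U(b)$ consist of the lower sheet of $b$ and the upper sheets within distance 1 of $b$. No location outside $U$ has a potential parent in $U$. By (3.2), $U$ contains at most $C$ circuits.

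Fix $y$. If a set of locations is listed one at a time, call a location *cut* at a given stage if it and its parents include both a listed and a not yet listed member of the set.

**Lemma 3.2.** *(a) With probability at least $1-e^{-n}$, the circuits in $U$ and their descendants lie in a set of $\operatorname{poly}(n)$ locations that can be listed as follows, in an order determined by the instructions. At each stage, all but $Cn$ cut locations are gates reading wires or wire locations reading gates, as designed, within two consecutive levels of each circuit. In particular at most $CKn$ locations are cut.*

*(b) For $x\in U$, the bound $CKn$ holds for $x$ and its descendants, with $x$ listed first, on an event $G_{x,y}$ of probability at least $1-e^{-n}$. This event depends only on the errors in a set $S(x)\subset U$ of $\operatorname{poly}(n)$ locations later than $x$, which then contains the descendants. Each location belongs to at most $\operatorname{poly}(n)$ sets $S(x)$.*

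*Proof.* The *shadow* of a piece is the set of errors reachable from it by steps to potential children, through errors only. The pieces and their shadows contain all descendants.

For each upper sheet of $U$, form the clusters of errors in its union with the lower sheet, connecting each location to its potential parents. Call a cluster *exceptional* if it touches two pieces, or if it touches one and has more than $n^{1/10}$ elements. Outside exceptional clusters, each location of a piece or shadow is attached to exactly one piece. At most $n$ such locations are attached to any piece.

List the pieces by starting time, each together with its attached locations, and insert exceptional locations according to their own time. A cut location then lies within time $CH$ of the current stage. It is attached to the current piece, or is exceptional, or is a child of an exceptional location, or reads another piece as designed.

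It remains to count exceptional locations in a time window of length $CH$. By Lemma 2.2(b), at most $Kn\,O(1)^s$ connected sets of size $s$ meet the window and touch two pieces. At most $\operatorname{poly}(n)O(1)^s$ touch one piece. Let $Z$ be the total size of the exceptional clusters meeting the window, for one pair of sheets. Given $\vartheta$, for small $\varepsilon'$ and large $n$ we have
$$\mathrm E\,e^{\vartheta Z}\le\prod_\Gamma\big(1+(e^{\vartheta}J\varepsilon')^{|\Gamma|}\big)\le e^n ,$$
where $\Gamma$ ranges over the possible exceptional clusters. Choose $\vartheta$ large in terms of $m$. Then, with probability $1-O(e^{-2n})$, these clusters and their potential children contain at most $n$ locations. A union bound over $\operatorname{poly}(n)$ windows proves (a). The event involves only errors within distance $Cn$ of the pieces.

For (b), keep only the locations later than $x$ and add $\{x\}$ as a piece. If $x$ is farther than $Cn$ from the circuits, simply require its shadow to have at most $n$ elements. ∎

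We use these lists as canonical paths [11]. Take two configurations produced by the same noise, except at the sources of the change. Pass from one to the other in the listed order. Each intermediate configuration is produced by overwriting $\xi$ at some cut locations. We shall use the following elementary bound.

> If $\xi$ is overwritten at no more than $s$ locations, within a set of size $s'$ determined by the layers, the new noise has density at most $2^{s'}\varepsilon^{-s}$. $\qquad(3.3)$

Also, since the kernels $\gamma_z$ have densities bounded above and below, the mean square change of $g$ under a bit flip at $z$ is $O(D_z(g))$.

**Proposition 3.3.** *There is an absolute constant $C_1\ge1$ with the following property. Let $Z$ be a finite set of vertices of sizes at most $2n$. Let $E$ be determined by the noise in the slices within distance $2$ of $Z$. For every probability measure $\nu=g^2\mu$,*
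$$\nu(E)\le2\mu(E)+\varepsilon^{-C_1Kn}\sum_{z}D_z(g), \tag{3.4}$$
*where $z$ ranges over the sites whose slice is within distance $3$ of $Z$.*

*Proof.* Let $\bar g$ be the average of $g$ over the noise in the slices within distance 2 of $Z$. Then $\nu(E)\le2\mu(E)+2\|g-\bar g\|^2$. By the Efron–Stein inequality, it suffices to bound the mean conditional variance $\operatorname{Var}_Ug$ with respect to the noise in one set $U$. We adapt the martingale argument for constrained Poincaré inequalities of [17].

The noises at different locations $x$, each taken for all $y$, are independent. Let $\mathrm E_x$ average the noise at $x$, and put $Q_x=1-\mathrm E_x$. Order $U$ linearly, compatibly with time. The Hoeffding decomposition gives
$$\operatorname{Var}_Ug=\sum_x\|Q_x\mathrm E_{>x}g\|^2 .$$

Let $1-h_{x,y}$ be the conditional expectation that resamples the noise at $(x,y)$. Enumerate each residue class of $y$ modulo 5. Put $P_{x,y}=h_{x,y}\prod_{y'}(1-h_{x,y'})$, where $y'$ precedes $y$ in its class. Within a class, these are mutually orthogonal projections. By (2.1) and tensorization,
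$$\operatorname{Var}_Ug\le O(1)\sum_{x,y}\|P_{x,y}\mathrm E_{>x}g\|^2 .$$

Write $\mathrm E_{>x}=\mathrm E_{S(x)}\mathrm E'$, $G=G_{x,y}$ and $\psi=P_{x,y}\mathrm E'g$. Bounding the covariance of $1_G$ and $\psi$ by Cauchy–Schwarz gives
$$\|\mathrm E_{S(x)}\psi\|\le2\|\mathrm E_{S(x)}(1_G\psi)\|+2e^{-n/2}\|(1-\mathrm E_{S(x)})\psi\| .$$
The first norm on the right is at most $\|1_Gh_{x,y}g\|$, since $1_G$ commutes with $P_{x,y}$ and $\mathrm E'$. The squares of the last norm sum over $y$ to at most $5^k\|Q_x(1-\mathrm E_{S(x)})\mathrm E'g\|^2$. A Hoeffding component contributes here only if its largest index lies in $S(x)$, which happens for at most $\operatorname{poly}(n)$ values of $x$. These terms can therefore be absorbed, leaving
$$\operatorname{Var}_Ug\le O(1)\sum_{x,y}\|1_{G_{x,y}}h_{x,y}g\|^2 .$$

On $G_{x,y}$, join the configurations before and after resampling by the list of Lemma 3.2(b). The first step changes one site, with bounded density up to a bit flip. The other steps are bit flips, from configurations of density at most $(2/\varepsilon)^{CKn}$ by (3.3). There are $\operatorname{poly}(n)$ steps, and each site is used by at most $\operatorname{poly}(n)$ pairs $(x,y)$. This proves (3.4). ∎

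### 3.3. Moving a token

A *token* on $v$ means that $\xi$ is overwritten by 1 on the initial bundle of input $2K$ of its counter, at $y=0$.

Call a transition $e$ *good* if the event of Lemma 3.2(a) holds for $U(e)$ at $y=0$, and all bundles at $y=0$ in the adjacent counters and in their rotors are perfect. This has probability at least $1-2e^{-n}$. It depends only on slices within distance 2 of $e$.

**Lemma 3.4.** *Let $e$ be good, with a token on its source (if it has one) and none on its targets. Then $e$ can be* fired*: a sequence of $\operatorname{poly}(n)$ bit flips in $U(e)$ removes the source token and puts tokens on the targets. Along this sequence:*

*(a) the overwriting in $U(e)$ costs a density factor at most $\varepsilon^{-Cn}$;*

*(b) the adjacent places stay safe, and the lifted angle $\varphi_e$ goes from $0$ to $2K$ within $[0,2K]$.*

*Proof.* Use stages $i=0,\dots,2K$. At stage $i$, turn on input $i$ of the rotor and of the targets, and input $2K-i$ of the source. A nonexistent input means that none is on. The ideal programs make no flips during their passes, since the rotor is on the code and the residuals vanish.

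At consecutive stages the ideal runs therefore differ in at most six registers per circuit: two inputs, two scratch registers, one output and one copy. By Lemma 2.3(b), the configurations differ in at most $Cn$ gates and wire outputs per level.

Join consecutive stages by Lemma 3.2(a). A cut location needs overwriting only if one of its parents differs between the two stages. So (3.3) applies with $s=Cn$ and $s'=CKn$, and (a) follows once $\varepsilon\le2^{-K}$. The majority values of the outputs change only in the bits that differ between the stages. This gives (b). ∎

The exponent in Lemma 3.4(a) has no factor $K$. Moving a token is thus much cheaper than violating conservation.

## 4. A stationary measure that is not Gibbs

### 4.1. Choice of the net

Put $\alpha=3C_1$, $\beta=c_1/2$ and $\kappa=\beta/(4(2\alpha+\beta))$. Define
$$n_{j+1}=\lceil(1+\kappa)n_j\rceil,\qquad t_j=Kn_j\log(1/\varepsilon),\qquad P_j=\lceil e^{\kappa\alpha t_j}\rceil .$$
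Let $B_j$ be a power of two within a factor 2 of $e^{\kappa(\alpha+\beta)t_j}$. Put $w_0=1$ and $w_{j+1}=w_j/P_j$.

We first describe a tree, the *plan*. A *module* of generation $j$ has places $v_{P_j},\dots,v_1$, where $v_r$ has weight $rw_{j+1}$. For $r\ge2$, a transition leads from $v_r$ to two targets: $v_{r-1}$ and a new place of weight $w_{j+1}$. These new places and $v_1$ are the tops of complete binary trees with $B_j$ leaves. The places of these trees have weight $w_{j+1}$, and their edges are transitions with one source and one target. Each leaf is the first place of a module of generation $j+1$. A root transition without source feeds the single module of generation 0.

The net is a redundant version of the plan.

* Replace each place by $q$ *hubs*. A hub is a directed path of bounded length, with a port for each link that uses it. Ports are at distance at least 10 from each other, and incoming ports precede outgoing ones.
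* For each transition $e$ of generation $j$, and each choice of hubs for its places, insert $q$ *links*. A link is a copy of $e$ joined to its ports by directed paths of $\lceil e^{n_j/2}\rceil$ transitions.

Weights and generations are inherited, and generation $j$ has bundle size $n_j$. Then (3.1) holds.

Call a hub or link good if all its transitions are good. Call a transition of the plan *open* if each of its places has a good hub and each choice of hubs has a good link. By (3.2), the $q$ alternatives are independent. Hence a transition of generation $j$ is closed with probability at most $e^{-qn_j/3}$. Generation $j$ of the plan has at most $e^{Ct_j}$ vertices, uniformly in large $n_0$. So we can choose $q$ such that
$$\sum_e\mu(e\text{ is closed})\le1/16 . \tag{4.1}$$

We now embed the net. For $r\ge2$, the generations with $e^{n_j/2}\le2r$ contain $r^{O(1)}$ vertices. Later generations consist of bounded parts joined by paths longer than $2r$. Thus every ball of radius $r\ge2$ has at most $r^\rho$ vertices, with $\rho$ independent of $n_0$. Krauthgamer and Lee [12] proved that a finite graph with this property maps injectively into $\mathbb Z^{O(\rho\log\rho)}$, with adjacent vertices at distance 1. By compactness, so does the net.

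Colour the vertices with boundedly many colours, so that vertices with images within distance 10 have different colours. For each colour, add as a coordinate the graph distance to that colour class, truncated at 5. This gives (3.2) and fixes $m$. We then fix $\varepsilon'$ and $n_0$.

Let $V_j$ be the number of vertices of generation $j$ in the net, and put $\theta_j=\prod_{i<j}B_i^{-1}$. Since $\kappa\sum_{i<j}t_i\sim t_j$, and since $K$ is large, we have for large $j$
$$w_j=e^{-(\alpha+o(1))t_j},\qquad\theta_j=e^{-(\alpha+\beta+o(1))t_j},\qquad V_j\operatorname{poly}(n_j)\le e^{(2\alpha+3\beta/2)t_j}. \tag{4.2}$$

### 4.2. A lower bound on the Fisher information

Let $u_R=\sum w_vu_v$, summed over the places of generation at most $R$. Let $\partial$ be the set of sites in the slices of those transitions of the net that lead from generation $R$ to generation $R+1$. Put $a_z=u_R$ for $z\in\partial$, and $a_z=0$ otherwise. Define
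$$I(g)=\sum_zI_z(g),\qquad I_z(g)=\iint\Big(g(\omega^{z,s})\,e^{-[a_z(\omega^{z,s})-a_z(\omega)]/2}-g(\omega)\Big)^2ds\,d\mu .$$
This is a Fisher information relative to $e^{u_R}\mu$ on $\partial$, and relative to $\mu$ elsewhere. Below, $\mu(g^2)=1$ and $g$ lies in the domain of the Dirichlet form $\sum_z D_z$, in which local functions are dense.

Outside $\partial$ we have $I_z=D_z$. On $\partial$ we have $D_z\le CI_z+Cw_R^2$, and the last term is needed only at output gates with $y=0$. We shall apply (3.4) in generation $j$ with a coefficient $\theta_j$ or $w_j^2\operatorname{poly}(n_j)$. By (4.2):

> These coefficients, multiplied by $e^{C_1t_j}$, tend to $0$. The terms $Cw_R^2$ contribute in total at most $e^{(-\alpha+C_1+3\beta/2+o(1))t_R}=o_R(1)$. $\qquad(4.3)$

**Proposition 4.1.** *There is $c_0>0$ such that $I(g)\ge c_0$ for all large $R$ and all such $g$.*

*Proof.* We may assume that $g$ is local. Choose a *route* by selecting an independent uniform child at each branching place of the plan. Fire the root and send the tokens along the route, depth first. After a splitting transition, the emitted token moves first. Delete each token when it reaches a fixed generation beyond $R+1$ and beyond the support of $g$. A transition $e$ of generation $j$ is used with probability $\theta_e\le\theta_j$.

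If all transitions used are open, Lemma 3.4 implements this procedure through the first good hubs and links. At most two tokens wait in each generation. While a transition $e$ of generation $j$ is being implemented, the configuration therefore has density at most
$$O(1)^{j+1}\,\varepsilon^{-C(n_0+\dots+n_{j+1})}\le O(1)^{j+1}e^{Ct_j/(\kappa K)} .$$
The first factor accounts for the choices of hubs and links. The implementation uses at most $e^{n_j}$ flips.

Let $\omega_0,\omega_1,\dots$ be the successive configurations. Let $A_s$ be the sum of the increments of $a_z$ over the flips up to step $s$, where $z$ is the site flipped. By Lemma 3.4(b), a token of weight $w$ crossing $\partial$ contributes $-w$. The crossing weights sum to 1. Thus $|A_s|\le1$, and the final value of $A_s$ is $-1$. The final value of $g$ is $g(\omega_0)$.

Telescoping $g(\omega_s)e^{-A_s/2}$ now bounds $(e^{1/2}-1)|g(\omega_0)|$ by a sum of differences of the kind that define $I_z$. Let $\chi$ be the probability, over the route, that all transitions used are open. Let $I^e$ be the sum of $I_z$ over the slices within distance 1 of the hubs and links of $e$. Averaging over routes and taking $L^2(\mu)$ norms, we get for large $K$
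$$\|g\chi\|\le O(1)\sum_j\sum_{e\text{ in generation }j}\theta_je^{\beta t_j/8}\sqrt{I^e}\le O(1)\Big(\sum_jV_j\theta_j^2e^{\beta t_j/4}\Big)^{1/2}\sqrt{I(g)} .$$
The series converges by (4.2).

On the other hand, (3.4), (4.1) and (4.3) give
$$\|g(1-\chi)\|^2\le\sum_e\theta_e\,\nu(e\text{ is closed})\le\tfrac18+O(I(g))+o_R(1).$$
All constants are independent of $R$. Since $\|g\|=1$, the claim follows. ∎

### 4.3. Proof of Theorem 1.1

Let $\Lambda_j$ be the finite set of sites that carry output gates at $y=0$ in generations at most $j$. For $z\notin\Lambda_j\cup\partial$, the oscillation $\operatorname{osc}_zu_R$ vanishes unless $z$ carries an output gate affecting an unsafe place. Hence
$$\sum_{z\notin\Lambda_j\cup\partial}\nu\big((\operatorname{osc}_zu_R)^2\big)\le\sum_{i\ge j}w_i^2\operatorname{poly}(n_i)\sum_{v\text{ in generation }i}\nu(v\text{ is unsafe}).$$
By (4.2), the series $\sum_iV_iw_i^2\operatorname{poly}(n_i)e^{-c_1t_i}$ converges. Lemma 3.1, (3.4) and (4.3) therefore bound the right side by
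$$\delta_j\,(1+I(g))+o_R(1),\qquad\text{where }\delta_j\to0\text{ as }j\to\infty. \tag{4.4}$$

Let $L^R$ be obtained from $L$ by using, on $\partial$, the heat-bath kernels of $e^{u_R}\mu$. Only finitely many kernels change, so $L^R-L$ is bounded on $L^2(\mu)$. Start this dynamics from $\mu$, and let $\nu_\tau=g_\tau^2\mu$ be its law at time $\tau$. The density lies in the domain of $L$, and is bounded above and away from zero on bounded time intervals.

Following Holley [8], consider the free energy $F(\tau)=\nu_\tau(\log g_\tau^2-u_R)$, which is bounded below. Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, there is $c_2>0$, independent of $R$, such that
$$F'(\tau)\le-c_2I(g_\tau)-\sum_{z\notin\partial}\nu_\tau(L_zu_R).$$

Apply (1.2) and (4.4) to the terms with $z\notin\Lambda_j$, and use $I(g_\tau)\ge c_0$. For a fixed large $j$ and all large $R$, these terms total at most $c_2I(g_\tau)/2$ in absolute value. The function $\Psi=-\sum_{z\in\Lambda_j}L_zu_R$ is local, continuous and independent of large $R$. We obtain
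$$F'(\tau)\le-c_0c_2/2+\nu_\tau(\Psi).$$

Any limit point $\nu^R$ of the time averages of $\nu_\tau$ is stationary for $L^R$ and satisfies $\nu^R(\Psi)\ge c_0c_2/2$. Let $\nu$ be a weak limit point of $\nu^R$ as $R\to\infty$. For local continuous $\psi$ we have $L^R\psi=L\psi$ when $R$ is large, so $\nu$ is stationary for $L$. But $\nu(\Psi)>0$, so (1.1) fails.

This proves the theorem for $d=m+124+k$. In higher dimensions, stack noninteracting copies of the system and take the product of copies of $\nu$. ∎

## Appendix A: Proof of Proposition 2.1

Notation in this appendix is local to it, and $\lambda$ is large. The idea is that a very small field can steer the dynamics in any direction. A long-lived droplet could then be copied to many places, which equilibrium estimates forbid.

### A.1. Static estimates

Let $\mu_h^\Lambda$ be the Poisson process of intensity $\lambda e^h$ in a box $\Lambda$, weighted by $e^{-\lambda|\hat\omega|}$. Its conditional intensity
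$$\lambda_h(x,\omega)=\lambda e^h\exp\big(-\lambda|\hat x\setminus\hat\omega|\big)$$
is increasing in $h$ and in $\omega$. This measure is the red marginal of the two-colour model, in which blue points have intensity $\lambda$ and points of different colours are more than 2 apart.

Put $\ell_0=\lceil\lambda^{500k}\rceil$ and $\ell_{j+1}=\ell_j^{20}$. At scale $\ell=\ell_j$ we use
$$T=\ell^{10},\quad h=\ell^{-7},\quad n=\ell^{500},\quad V=\ell^{600},\quad L=\lfloor\ell^{1/(2k)}\rfloor,\quad M=\frac{L}{20(k+1)^2},$$
and $\Lambda=[-3\ell^{20},3\ell^{20}]^k$. Join occupied cells at distance at most 4 into *clusters*. Let $N$ count the points in clusters containing at least $M$ points. Put $\rho=\mu_h^\Lambda(\,\cdot\,|N\le V)$.

**Lemma A.1.** *We have $\rho(N\ge s)\le4\exp(-s^{0.99}/2)$. The $\rho$-probability that $n$ given cells at mutual distances at least $\ell$ are all occupied is at most $e^{-c\lambda n}$.*

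*Proof.* We use the random-cluster representation of [2], joining points within distance 2 into components. Let $\rho^0$ be the unconditioned two-colour model in which the factor $e^h$ is given only to points of red components with fewer than $M$ points.

Summing over colours gives each component a weight in $[1,4]$, and a new point merges at most $C$ components. So the uncoloured process has conditional intensity between $c\lambda$ and $4\lambda$. It lies stochastically between the corresponding Poisson processes [7]. Put $p=e^{-c\lambda}$.

Call a cell a *hole* if it is not joined to infinity through cells containing points of either colour. Red points lie in holes. Join holes at distance at most 4 into *groups*. The inner boundary of a group consists of empty cells and is connected at bounded range [21]. If it has $s$ cells, the group has at most $Cs^{k/(k-1)}$ cells. There are at most $C^s$ such groups containing a given cell.

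Specify disjoint groups $G_i$ with boundary sizes $s_i$, containing $r_i\ge M$ red points. By the two Poisson comparisons, their probability is at most
$$\prod_ip^{s_i/2}\,\mathrm P\big(\mathrm{Poi}(4\lambda|G_i|)\ge r_i\big)^{1/2}\le\prod_ip^{s_i/4}e^{-2r_i^{0.99}} .$$
Indeed, either the Poisson factor is at most $e^{-r_i}$, or $s_i\ge c(r_i/\lambda)^{1-1/k}\ge2r_i^{0.99}$. Summing gives $\rho^0(\exp N^{0.99})\le2$.

Moreover $d\rho/d\rho^0\le2e^{hN}1_{N\le V}\le2\exp(N^{0.99}/2)$. This proves the first claim, and also gives $\rho(E)\le3\rho^0(E)^{1/2}$ for every event $E$.

A group containing $r\ge2$ of the given cells has at least $cr\ell$ cells. Since $r\le n$, its boundary has at least $r$ cells. The Peierls sum under $\rho^0$ is therefore at most $(2\sqrt p)^n$, which proves the second claim. ∎

### A.2. A chain that can be steered

Define one step of a chain $Q_h$ in a box as follows. During a unit time interval, the old points die at independent uniform times. New points are born at rate $\lambda_h(x,\text{current configuration})$, and do not die during this step. We construct births by thinning a marked Poisson process of rate $2\lambda$. The result is increasing in the initial state, in the Poisson noise and in the death times. Write $Q=Q_0$.

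Start from $\mu_h^\Lambda$. The forward equation shows that at time $t\in(0,1)$ the configuration has law $\mu_h^\Lambda$, with each point new independently with probability $t$. The reversed process has the same description, with old and new exchanged. So $Q_h$ is reversible. The same holds for $\rho$ if births leaving $\{N\le V\}$ are suppressed.

Put $\mathcal E(f)=\int\mu_0^\Lambda[\lambda_0(x,\omega)(f(\omega\cup x)-f(\omega))^2]\,dx$. Then
$$\langle f,(1-Q)f\rangle\le C\,\mathcal E(f). \tag{A.1}$$
To see this, use the forward–backward martingale decomposition [16]. Twice the increment of $f$ is the difference of two martingales, each of variance $2\mathcal E(f)$, plus the time integral of
$$\sum_{x\in\omega}\Big(\frac{1_{x\text{ old}}}{1-t}-\frac{1_{x\text{ new}}}{t}\Big)\big(f(\omega\setminus x)-f(\omega)\big).$$
The $L^2$ norm of this sum is $\sqrt{\mathcal E(f)/(t(1-t))}$, which is integrable.

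We also need an *exit bound*. Start from $\rho$. Perform polynomially many (in $\ell$) steps of $Q_h$, or heat-bath updates with field $h$ in cubes of volume at most $\ell^{10}$. The law then stays within $\exp(-\ell^{590})$ of $\rho$ in total variation. Indeed, rejecting exits from $\{N\le V\}$ preserves $\rho$. An exit requires either $N\ge V/2$ beforehand or $V/4$ new points in one cube. Lemma A.1 and the Poisson tail bound these two events.

### A.3. Copying a droplet

Let $Y_\ell$ be obtained from the empty configuration by $k+1$ rounds of heat-bath updates with field $h$. In round $r=0,\dots,k$, we update all blocks of a grid of period $L$. The blocks are separated by corridors five cells wide, and the grid is shifted diagonally by $\lfloor rL/(k+1)\rfloor$. The field $Y_\ell$ has range of dependence at most $CL$.

We allow initial states to contain completely filled cells. These persist during the first step of the chain and then disappear. Call an increasing event $E$, depending on $[-\ell,\ell]^k$, *$\ell$-rare* if
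$$\mathrm P(Y_\ell\cup S\in E)\le\exp(-\ell^{20})$$
for every union $S$ of at most $\ell^{18}$ cells.

Let $E_0$ be the event that cell 0 is occupied. Put $\delta_0=e^{-\sqrt\lambda}$, and $\delta_j=e^{-10T_j}$ for $j\ge1$. Define
$$E_{j+1}=\{\omega:\ Q^{T_j}(\omega,E_j)>\delta_j\},$$
where the chain runs in $[-\ell_{j+1},\ell_{j+1}]^k$.

**Lemma A.2.** *For every $j\ge1$, the event $E_j$ is $\ell_j$-rare.*

*Proof.* We prove that $E_{j+1}$ is rare, assuming that $E_j$ is rare if $j\ge1$. Work at scale $\ell=\ell_j$. Choose $n$ distinct vectors $a_i\in10\ell L\,\mathbb Z^k$ of norm at most $\ell^2$, and put $E^*=\bigcap_i(E_j+a_i)$.

*Step 1: $E^*$ is unlikely.* For $j=0$, Lemma A.1 gives $\rho(E^*)\le e^{-c\lambda n}$. For $j\ge1$ we claim that
$$\rho(E^*)\le\exp(-\ell^{511}). \tag{A.2}$$

Run the $k+1$ rounds in $\Lambda$ from $X\sim\rho$ and from $Y=\emptyset$, using the monotone disagreement coupling of [1]. In each block, this coupling reveals cells within interaction range of known disagreements, and couples the remaining cells identically. Thus $Y\subset X$. Each disagreement in a block is joined, within a cluster of $X$, to an earlier disagreement in a corridor.

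Each cell is at distance at least $L/(3(k+1))$ from the corridors in some round, since each coordinate rules out at most one round. Tracing a final disagreement backwards therefore meets, within distance $L$, a cluster with at least $M$ points. By Lemma A.1 and the exit bound, the values of $N$ in the rounds sum to at most $\ell^{517}$, except with probability $\exp(-2\ell^{511})$. In that case there are at most $(3L)^k\ell^{517}\le n\ell^{18}/2$ disagreeing cells.

If moreover $X\in E^*$, then for at least half of the indices $i$ we have $Y\cup S\in E_j+a_i$ for some set $S$ of at most $\ell^{18}$ cells. These events are independent. By a union bound over $S$, each has probability at most $\exp(\ell^{19}-\ell^{20})$. This proves (A.2).

*Step 2: steering.* Let $\omega$ be finite, and put $v_i=a_i/(T-1)$. Every line parallel to an axis meets $\hat\omega$ in intervals of length at least 4. Hence translating any subset of the points by $v_i$ changes $\log\lambda_0(x,\cdot)$ by at most $C\lambda|v_i|\le h$.

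Using a common noise, let $Z^i$ evolve from $\omega$ like $Q$, with two changes. The old points are translated by $v_i$ when birth rates are computed, and the box moves by $v_i$ at each step. Then $Z^i_s-sv_i$ is a copy of the chain $Q$. Also, $Z^i_s$ is contained in the chain $Q_h$ in $\Lambda$ started from any $X\supset\omega$. Harris's inequality gives
$$Q_h^{T-1}(X,E^*)\ge Q^{T-1}(\omega,E_j)^n. \tag{A.3}$$

*Step 3: conclusion.* Let $\ell'=\ell^{20}$, and let $S$ have at most $\ell'^{18}=\ell^{360}$ cells. On $[-\ell',\ell']^k$, the field $Y_{\ell'}$ is dominated by the result $X_0$ of the same updates, performed with field $h$ from $\rho$. Run $Q_h$ from $X_0\cup S$.

Suppose that $Y_{\ell'}\cup S\in E_{j+1}$. With conditional probability at least $\delta_j/2$, the first step of $Q$ leads to a state $\omega$ with $Q^{T-1}(\omega,E_j)>\delta_j/2$. Discard the event that the first step of $Q_h$ has more than $\ell^{361}$ births within distance 4 of $S$. This costs at most $\delta_j/4$.

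On the remaining paths, filling $S$ multiplies the path density of $Q_h$ by at most $\exp(C\lambda\ell^{361})\le\exp(\ell^{362})$. By (A.3) and the exit bound,
$$\mathrm P(Y_{\ell'}\cup S\in E_{j+1})\,\frac{\delta_j}4\Big(\frac{\delta_j}2\Big)^n\le e^{\ell^{362}}\big(\rho(E^*)+e^{-\ell^{590}}\big).$$
By Step 1, the probability on the left is at most $\exp(-\ell^{400})=\exp(-\ell'^{20})$. ∎

### A.4. The Poincaré inequality

Now let $Q$ run in an arbitrary finite box $\Delta$. Influence travels along sequences of noise points that are increasing in time and have steps of length at most 4. The expected number of such sequences of length $r$, from a given cell and within time $T$, is at most $(C\lambda T)^r/r!$. Consequently $Q^{T_j}(\omega,E_j)\le2\delta_j$ for $\omega\notin E_{j+1}$. By reversibility and the Schur test,
$$\|1_{E_j}Q^{T_j}1_{E_{j+1}^c}\|\le\sqrt{2\delta_j}.$$

Let $\Pi$ be the spectral projection onto $|Q|\ge e^{-1}$, and put $\alpha_j=\|1_{E_j}\Pi\|$. Any $f$ in the range of $\Pi$ equals $Q^{T_j}f'$, with $f'$ in that range and $\|f'\|\le e^{T_j}\|f\|$. Hence
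$$\alpha_j\le e^{T_j}\big(\sqrt{2\delta_j}+\alpha_{j+1}\big).$$
For large $j$, Lemma A.2 with $S=\Delta$ shows that $E_j$ contains no configuration in $\Delta$, so $\alpha_j=0$. Downward induction gives $\alpha_j\le e^{-3T_j}$ for $j\ge1$. With $\tau=2T_0$, we obtain
$$\|1_{E_0}Q^{\tau}\|\le\sqrt{2\delta_0}+\alpha_1+e^{-T_0}\le2\sqrt{\delta_0}. \tag{A.4}$$
The same bound holds for every translate of $E_0$.

Couple the stationary chain $X$ with the chain started empty. A disagreement at time $r\tau$ requires cells $y_0,\dots,y_r$ such that $X_{i\tau}$ occupies $y_i$, and such that consecutive cells are joined by a sequence of noise points. The transition operator restricted to one such passage has norm at most $2\sqrt{\delta_0}$, by (A.4). Its norm is also at most the square root of the probability that the noise sequence exists.

These norms sum over the end cell to at most $(C\lambda T_0)^k\,2\sqrt{\delta_0}+\frac14\le\frac12$, because $T_0$ is polynomial in $\lambda$. The disagreement probability is thus at most $|\Delta|2^{-r}$, and $Q$ has spectral gap at least $c/T_0$. By (A.1),
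$$\operatorname{Var}F\le O(1)\,\mathcal E(F) \tag{A.5}$$
uniformly in $\Delta$. For bounded local $F$, this passes to the monotone limit $\pi^0=\lim_\Delta\mu_0^\Delta$.

Let $\pi^1$ be the blue marginal of the corresponding two-colour measure. It is Gibbs for the same one-colour model. A cell containing a red point, or no blue point, is a hole. The Peierls bound therefore gives the first assertion of Proposition 2.1.

Let $f$ be a bounded local function of the blue points, and put $F=\mathrm E[f|\text{red}]$. Given the red points, the blue points form a Poisson process. Adding a red point $x$ conditions this process to avoid $\hat x$, an event of probability at least $e^{-4^k\lambda}$. Hence
$$(F(\omega\cup x)-F(\omega))^2\le O(1)\operatorname{Var}\big(\mathrm E[f|\text{red},\ \text{blue in }\hat x]\ \big|\ \text{red}=\omega\big).$$
By independence on disjoint sets, the integral over $x$ is at most $O(1)\operatorname{Var}(f|\text{red}=\omega)$. Now (A.5) gives $\operatorname{Var}f\le O(1)\,\mathrm E\operatorname{Var}(f|\text{red})$.

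This says that the maximal correlation between the two colours is less than 1, which is a symmetric property. So for a function $f$ of either colour,
$$\operatorname{Var}f\le O(1)\,\mathrm E\operatorname{Var}(f|\text{other colour}).$$
Given the other colour, the residue classes of cells are independent. The Efron–Stein inequality yields (2.1). ∎

## Appendix B: Details from Section 2.3

### B.1. Proof of Lemma 2.2

The wires use Toom's error correction [22], moved through space as in [5]. The estimate is a version of the two-charge contour argument in [20].

A wire has rows $\{0,\dots,w_t\}^2$, with $w_t=t+10$ and $1\le t<H$. Row 1 copies the source. Put $\phi_t(i)=\lfloor i(1-6/w_t)\rfloor$ and
$$\eta(t,i,j)=\bigvee_{b\in\{0,5\}}\ \bigwedge_{a\in\{0,5\}}\eta\big(t-1,\phi_t(i)+a,\phi_t(j)+b\big).$$
The output is $(H-1,0,0)$, and we keep only its ancestors. Row $t$ then has side at most $C\min(t,H-t)$.

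*Proof of (a).* Call a location *wrong* if its bit differs from that of the source. Let $\sigma$ be the coordinate $i$ if the source is 0, and $j$ if it is 1. A wrong non-faulty location $x$ has wrong parents $x^-,x^+$ with $\sigma(x^-)=\phi_t(\sigma(x))$ and $\sigma(x^+)=\sigma(x^-)+5$. Join it to both. A *$t$-cluster* is a component of this graph restricted to times at most $t$.

Let $x,x'$ lie in row $t$ and in the same $t$-cluster, with *span* $s=\sigma(x')-\sigma(x)$. Suppose that all spans in all rows $t'\le t$ are at most $w_{t'}/2$. We claim that the cluster contains a connected set $\Gamma\ni x,x'$, with $f$ faults, such that
$$|\Gamma|\le1+12(f-1)-2s. \tag{B.1}$$

If either point is faulty, then $x=x'$ and we take $\Gamma=\{x\}$. Otherwise $\sigma(x'^+)-\sigma(x^-)\ge s+1$. Join $x^-$ to $x'^+$ through $r+1$ distinct $(t-1)$-clusters, linked by $r$ locations of row $t$. The spans from entry to exit in these clusters sum to at least $s+1-5r$. Apply (B.1) inductively to each of them, and add the at most $r+2$ locations of row $t$. This gives (B.1).

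In the first row having a span $s>w_t/2$, the same argument gives (B.1) with 6 added, and then $f\ge w_t/12$. So a wrong output implies the existence of a connected set of which at least a twelfth is faulty. This set either contains the output, or meets some row $t$ and has size at least $w_t/12$. A union bound gives probability at most $C\varepsilon^{1/12}$.

*Proof of (b) and (c).* Let $\Lambda$ be the least power of two with $\Lambda^{60}\ge n^2$, and put $H=100\Lambda^4$. Give the gates of each level distinct positions in $\Lambda^2\mathbb Z^{60}\cap[0,\Lambda^3]^{60}$, with the other 63 coordinates zero. Give the wires between two levels distinct labels in $\{0,\dots,\Lambda\}^{60}$. Also give them colours in $\{1,\dots,C\}$, distinct for wires sharing an endpoint.

With $\tau=\min(t,H-t)$, place row $t$ of a wire from $P$ to $P'$ at
$$\Big(\big\lfloor P+\tfrac tH(P'-P)\big\rfloor,\ \big\lfloor\tfrac\tau\Lambda\,\text{label}\big\rfloor,\ \tau\cdot\text{colour},\ i,\ j\Big)\in\mathbb Z^{123}.$$
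Rows move at bounded speed. Wires sharing their nearer endpoint are separated by at least $\tau$ in the colour coordinate. Other wires are separated by at least $c\Lambda$: in the first block of coordinates if $\tau\le\Lambda^2$, and in the second otherwise.

A location within distance $s$ of another piece therefore has $\min(\tau,\Lambda)\le Cs$. A whole wire has at most $C\Lambda^{12}\le n^{1/2}$ locations. This gives (b) and (c). When outputs of other sheets are read, the position lattices are nested, so the same construction applies with outputs at equal positions treated as one endpoint. ∎

### B.2. Proof of Lemma 2.3

We combine expander bundles [18] with a common coin [19].

Take a bounded degree regular graph on a bundle, with nontrivial normalized eigenvalues at most $1/200$ in absolute value. For small bundles use the complete graph with loops. Each gate of a new bundle, of size within a factor 2 of the old one, samples the neighbourhood of one vertex. Each vertex is used at most twice. If the old bundle has mean $\bar x$, Chebyshev's inequality shows that the fraction of samples deviating from $\bar x$ by more than $1/10$ is at most
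$$\min(\bar x,1-\bar x)/100. \tag{B.2}$$

An idle register is refreshed by sample majorities. An operation is applied to the sample majorities of its operands. If the operands have error fractions at most $a\le1/20$, the result has error fraction at most $3a/100$ plus its fraction of failed gates.

Before each operation, we *resolve* its operands one after another, by repeating the following round. A single gate with instruction 0 serves as a coin. It is copied by sample majorities through auxiliary bundles of sizes $1,2,4,\dots,n$. Each gate of the register then outputs 1 if its sample mean exceeds $2/3$, and 0 if it is below $1/3$. Otherwise it outputs its own copy of the coin. On a clean register the preceding error bound still holds, whatever the coin does. This proves (b).

Call a round *successful* if all but $n/50$ copies of the coin equal the majority value of the register at the level that is sampled. By (B.2), the register is then clean at the next level, unless that bundle is bad.

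Given the past, a round succeeds with probability at least $\varepsilon/2$. Indeed, with probability at least $1/2$, two things hold. First, each auxiliary bundle after the coin has a fraction at most $1/100$ of failed gates. Second, no path of errors within the round joins the auxiliary pieces to the others before the sampled level; this follows from Lemma 2.2(c). This event does not depend on the variable $\xi$ of the coin, and on it neither does the sampled register. That variable forces the required value with probability $\varepsilon$.

With $O(n)$ rounds per resolution, every resolution contains a successful round, outside an event of probability $\varepsilon^{Kn}$. An operand can then be unclean when read only if it has had a bad bundle since its latest resolution began. Each bad bundle therefore spoils at most its own register and the target of one operation. Assign to an unclean register the value it has when it next becomes clean, or its final majority. This gives the run required in (a). ∎

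## References

[1] J. van den Berg and C. Maes. Disagreement percolation in the study of Markov fields. *Ann. Probab.* 22, 1994.

[2] J. T. Chayes, L. Chayes and R. Kotecký. The analysis of the Widom–Rowlinson model by stochastic geometric methods. *Comm. Math. Phys.* 172, 1995.

[3] A. C. D. van Enter, R. Fernández and A. D. Sokal. Regularity properties and pathologies of position-space renormalization-group transformations. *J. Stat. Phys.* 72, 1993.

[4] J. Fritz. Stationary measures of stochastic gradient systems, infinite lattice models. *Z. Wahrsch. Verw. Gebiete* 59, 1982.

[5] P. Gács and J. Reif. A simple three-dimensional real-time reliable cellular array. *J. Comput. System Sci.* 36, 1988.

[6] Th. Gallay and S. Slijepčević. Energy flow in formally gradient partial differential equations on unbounded domains. *J. Dynam. Differential Equations* 13, 2001.

[7] H.-O. Georgii and T. Küneth. Stochastic comparison of point random fields. *J. Appl. Probab.* 34, 1997.

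[8] R. Holley. Free energy in a Markovian model of a lattice spin system. *Comm. Math. Phys.* 23, 1971.

[9] R. Holley and D. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. *Comm. Math. Phys.* 55, 1977.

[10] D. A. Huse and D. S. Fisher. Dynamics of droplet fluctuations in pure and random Ising systems. *Phys. Rev. B* 35, 1987.

[11] M. Jerrum and A. Sinclair. Approximating the permanent. *SIAM J. Comput.* 18, 1989.

[12] R. Krauthgamer and J. R. Lee. The intrinsic dimensionality of graphs. *Combinatorica* 27, 2007.

[13] H. Künsch. Non reversible stationary measures for infinite interacting particle systems. *Z. Wahrsch. Verw. Gebiete* 66, 1984.

[14] C. Ley and Y. Swan. Local Pinsker inequalities via Stein's discrete density approach. *IEEE Trans. Inform. Theory* 59, 2013.

[15] T. M. Liggett. *Interacting Particle Systems*. Springer, 1985.

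[16] T. J. Lyons and W. Zheng. A crossing estimate for the canonical process on a Dirichlet space and a tightness result. *Astérisque* 157–158, 1988.

[17] F. Martinelli and C. Toninelli. Towards a universality picture for the relaxation to equilibrium of kinetically constrained models. *Ann. Probab.* 47, 2019.

[18] N. Pippenger. On networks of noisy gates. *Proc. 26th FOCS*, 1985.

[19] M. O. Rabin. Randomized Byzantine generals. *Proc. 24th FOCS*, 1983.

[20] J. M. Swart, R. Szabó and C. Toninelli. Peierls bounds from Toom contours. Preprint, 2022.

[21] Á. Timár. Boundary-connectivity via graph theory. *Proc. Amer. Math. Soc.* 141, 2013.

[22] A. L. Toom. Stable and attractive trajectories in multicomponent systems. In *Multicomponent Random Systems*, Dekker, 1980.
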